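# Iwasawa's formula at bad primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Iwasawa's asymptotic formula governs the $p$-adic valuations of toric periods and twisted $L$-values of modular forms, with no hypothesis on the local representation at $p$. This includes supercuspidal primes. We deduce an asymptotic formula for the Tate–Shafarevich group along the cyclotomic $\mathbb Z_p$-extension, for every elliptic curve over $\mathbb Q$ and every $p\ge5$.

## 1. Introduction

Vatsal [V2] studies test vectors for toric periods on ramified representations of $GL_2$, because bad primes cannot be avoided in Iwasawa theory. For characters of large conductor, he and File–Martin–Pitale [FMP] show that a diagonal translate of the newvector is a test vector.

Iwasawa theory also needs the $p$-adic size of the periods of these vectors as the conductor grows. This size is normally read off from a $p$-adic $L$-function. At a supercuspidal prime, $U_p$ kills the newvector of every twist, and the usual construction gives nothing. We show that Iwasawa's formula holds nevertheless.

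### Results

Throughout, $p$ is odd, $\mathbf C=\mathbb C_p$, and $v$ is the valuation with $v(p)=1$. Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\mathbf C$, and compatible primitive $p^n$-th roots of unity $\zeta_n$. Put $d_n=p^n-p^{n-1}$.

Let $\mathcal G=\Delta\times\Gamma$, with $\Delta$ finite abelian and $\Gamma=\gamma^{\mathbb Z_p}\cong\mathbb Z_p$. The *branch* of a character $\chi_0$ of $\Delta$ consists of the characters $\chi_{n,u}$ that extend $\chi_0$ and send $\gamma$ to $\zeta_n^u$, where $u\in\mathbb Z_p^\times$.

**Definition.** A $\mathbf C$-valued function $F$ of $(n,u)$, or of $\chi_{n,u}$, *obeys Iwasawa's law* if there is $r\ge1$ with the following property. On each class of $(n\bmod r,\ u\bmod p^r)$, either $F$ vanishes for all large $n$, or there are $\mu,\lambda\in\mathbb Q$ such that
$$v(F)=\mu+\lambda p^{-n}\quad\text{for all large }n.$$

**Theorem A.** Let $f$ be a newform of weight 2, trivial character and any level. Let $K$ be any imaginary quadratic field, and $\mathcal G$ the Galois group of its ring class field of conductor $cp^\infty$, with $p\nmid c$. Fix a branch on which the root number of $L(f/K,\chi,s)$ is $+1$ for large $n$. Then there is $\Omega\in\mathbb C^\times$ such that
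$$p^n\,L(f/K,\chi_{n,u},1)/\Omega$$
is algebraic for large $n$ and obeys Iwasawa's law.

**Theorem B.** Let $f$ be a newform of weight $k\ge2$ and any level and character, with Shimura periods $\Omega_f^\pm$. On every branch of $\mathbb Z_p^\times$, the values $\tau(\chi)L(f,\chi^{-1},1)/\Omega_f^\pm$ obey Iwasawa's law, and the vanishing alternative does not occur. Here $\tau$ is the Gauss sum. If $f$ comes from an elliptic curve over $\mathbb Q$, then $\mu$ and $\lambda$ depend only on the branch and the parity of $n$.

**Theorem C.** Let $E/\mathbb Q$ be any elliptic curve and let $p\ge5$. Let $\mathbb Q_n$ be the $n$-th layer of the cyclotomic $\mathbb Z_p$-extension. Let $p^{e_n}$ be the order of $\text{Ш}(E/\mathbb Q_n)[p^\infty]$ modulo its maximal divisible subgroup. There are $a^\pm,b^\pm\in\mathbb Q$ such that, for large $n$,
$$e_n-e_{n-1}=a^\pm d_n+b^\pm,\qquad \pm=(-1)^n .$$

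Suppose that $E$ has potentially supersingular reduction. Let $\mathfrak h$ be the valuation, truncated at $1$, of the Hasse invariant of its smooth model over $\mathcal O_{\mathbf C}$. Then $\mathfrak h\in\{\frac13,\frac12,\frac23,1\}$, and:

1. If $\mathfrak h<1$, then $a^+=a^-\in\left\{\frac{\mathfrak h}{p-1},\ \frac{p(1-\mathfrak h)}{p-1}\right\}+\mathbb Z_{\ge0}$.
2. If $\mathfrak h=1$, then $\min(a^+,a^-)\in\frac p{p^2-1}+\mathbb Z_{\ge0}$.

We do not assume the finiteness of Ш, the Birch and Swinnerton-Dyer conjecture, or any condition on $E[p]$. We do not determine the $\lambda$-invariants or the non-negative integers in (1) and (2).

### Previous results

In the cyclotomic tower, such formulas were known in the following cases:

- ordinary reduction, by Mazur [Ma];
- potentially ordinary reduction, by the theory of Delbourgo [De] (see [LPP]);
- good supersingular reduction, announced by Nasybullin and proved by Kurihara, Perrin-Riou, Pollack, Kobayashi and Sprung [Ku, PR, Po, Ko, Sp].

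At additive potentially supersingular primes, Doyon–Lei [DL] found regular patterns numerically. Lei–Pollack–Pratap [LPP] treated quadratic twists of curves with good reduction and left the general case open. The best result there is due to Forrás–Lei [FL], for curves with CM by $\mathbb Q(i)$ or $\mathbb Q(\sqrt{-3})$ and $p$ inert.

The anticyclotomic theory covers ordinary and good supersingular primes [V1, PW], potentially ordinary primes (see [LN]), and forms with CM by $K$ [BKO, BKNO]. To our knowledge, none of the three theorems was known for a non-CM form that is supercuspidal at $p$.

### Method

The key step (§2) shows that a multiplicative character can be replaced by a piecewise additive one *without changing valuations*. The resulting additive sums have a simple expression in Witt vectors (§3). For Vatsal's test vectors we obtain this expression from admissibility modulo $p^k$ (§4). That argument develops two ideas in [V2]: trading the torus for a Borel subgroup, and reducing modulo $p$.

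Piecewise affine approximation also underlies Colmez's direct images of $(\varphi,\Gamma)$-modules. The bookkeeping in §7 follows Kobayashi [Ko, §10].

## 2. Linearizing a character

Let $L\subset\mathbf C$ be finite over $\mathbb Q_p$, and put $L_j=L(\zeta_j)$. By Tate [Ta, §3.1], there are $j_0\ge1$ and $C$ such that, for $n\ge j\ge j_0$, we have $[L_n:L_j]=p^{n-j}$ and
$$v(p^{j-n}\operatorname{Tr}_{L_n/L_j}x)\ge v(x)-Cp^{-j}\qquad(x\in L_n).$$
Let $\zeta$ have order $p^n$. Suppose $S=\sum_a c_a\zeta^a$, where $c_a\in L_j$ and $a$ runs through a complete residue system modulo $p^{n-j}$. Applying the estimate to $\zeta^{-a}S$ gives
$$v(c_a)\ge v(S)-Cp^{-j}.\tag{1}$$
Fix $m\ge j_0$ with $p^m>(p-1)C$.

**Lemma 1.** Let $g:\mathbb Z_p\to\mathbb Z_p$ satisfy $|g(x)-g(y)|\le p^{-m}|x-y|$. For every $n$, every $\zeta$ of order $p^n$, and every $\phi:\mathbb Z/p^n\to L$,
$$v\Big(\sum_x\phi(x)\zeta^{x+g(x)}\Big)=v\Big(\sum_x\phi(x)\zeta^{x}\Big).$$

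*Proof.* Let $g_i(x)$ be the value of $g$ at the least non-negative residue of $x$ modulo $p^i$. Then $g_i$ satisfies the same Lipschitz bound, so $x\mapsto x+g_i(x)$ is an isometry.

Put $S_i=\sum_x\phi(x)\zeta^{x+g_i(x)}$. Then $S_0$ is a root of unity times the right-hand sum, and $S_i$ is the left-hand sum when $i\ge n-m$. It suffices to prove $v(S_{i+1})=v(S_i)$ for $0\le i<n-m$.

Put $j=n-i-1\ge m$. For $0\le a<p^{i+1}$, put
$$c_a=\sum_{x\equiv a\ (p^{i+1})}\phi(x)\zeta^{x-a}\in L_j .$$
Then
$$S_i=\sum_ac_a\zeta^{a+g_i(a)},\qquad S_{i+1}-S_i=\sum_ac_a\zeta^{a+g_i(a)}\big(\zeta^{g_{i+1}(a)-g_i(a)}-1\big).$$
By (1), $v(c_a)\ge v(S_i)-Cp^{-j}$. Since $p^{i+m}$ divides $g_{i+1}(a)-g_i(a)$, the factor in parentheses has valuation at least $p^{m-j}/(p-1)>Cp^{-j}$. So either $S_i=S_{i+1}=0$, or $v(S_{i+1}-S_i)>v(S_i)$. ∎

**Proposition 2.** Let $h:\mathbb Z_p\to\mathbb Z_p$ be a locally analytic isometry, and let $s$ be large in terms of $L$ and $h$. For all $n\ge s$, $u\in\mathbb Z_p^\times$ and $\phi:\mathbb Z/p^n\to L$, the sum $\sum_x\phi(x)\zeta_n^{uh(x)}$ has the same valuation as
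$$\sum_{b=0}^{p^s-1}\zeta_n^{uh(b)}\sum_{y\bmod p^{n-s}}\phi(b+p^sy)\,\zeta_{n-s}^{uh'(b)y}.\tag{2}$$

*Proof.* The values of $h'$ are units, so $h_s(b+p^sy)=h(b)+p^sh'(b)y$ defines a bijective isometry of $\mathbb Z_p$. For $s$ large, $h-h_s$ is $p^{-m}$-Lipschitz on each disc $b+p^s\mathbb Z_p$, by local analyticity and compactness. It vanishes at $b$, so it is bounded by $p^{-m-s}$. Hence it is $p^{-m}$-Lipschitz on $\mathbb Z_p$. Apply Lemma 1 to $g=(h-h_s)\circ h_s^{-1}$, the function $\phi\circ h_s^{-1}$, and $\zeta=\zeta_n^u$. ∎

## 3. Sequences that obey Iwasawa's law

Let $\mathbf C^\flat$ be the tilt of $\mathbf C$, with valuation $v^\flat$ and ring of integers $\mathcal O^\flat$. Put $\varepsilon=(\zeta_n)_n\in\mathcal O^\flat$.

Let $\widetilde{\mathbf B}^\dagger\subset W(\mathbf C^\flat)[1/p]$ be the ring of overconvergent elements. These are the $z=\sum_{k\gg-\infty}p^k[z_k]$ with $v^\flat(z_k)\ge-C'(1+|k|)$ for some $C'$. For large $n$, the composite of $\varphi^{-n}$ with Fontaine's homomorphism $\theta$ is defined at $z$:
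$$\theta_n(z)=\sum_kp^k\,(z_k^{1/p^n})^\sharp .$$
We have $\theta_n\varphi=\theta_{n-1}$ and $\theta_n([\varepsilon])=\zeta_n$. On the unramified field $\mathbb Q_{p^r}$, the map $\theta_n$ is $\varphi^{-n}$.

Let $\operatorname{ord}z$ be the least $k$ with $z_k\ne0$. For large $n$ that term dominates, so
$$v(\theta_nz)=\operatorname{ord}z+v^\flat(z_{\operatorname{ord}z})\,p^{-n}.\tag{3}$$

For a $\mathbb Q_p$-subspace $A\subset\mathbf C$, let $\mathcal S(A)$ be the set of sequences given for large $n$ by a finite sum
$$y_n=\sum_j\alpha_j\theta_n(z_j),\qquad\alpha_j\in A,\quad z_j\in\widetilde{\mathbf B}^\dagger.$$
This set is stable under sums, shifts of $n$, and multiplication by $\zeta_n^c$ for $c\in\mathbb Z_p$.

Call $A$ *$r$-adapted* if it lies in the $\mathbb Q_{p^r}$-span of finitely many $\beta_i\in\mathbf C^\times$ whose valuations are distinct modulo $\mathbb Z$. A finite extension of $\mathbb Q_p$ is $r$-adapted for $r$ its residue degree: take powers of a uniformizer.

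**Lemma 3.** Let $A$ be $r$-adapted and $y\in\mathcal S(A)$. On each class of $n$ modulo $r$, either $y_n=0$ for large $n$, or $v(y_n)=\mu+\lambda p^{-n}$ for large $n$, with $\mu,\lambda\in\mathbb Q$.

*Proof.* Write $\alpha_j=\sum_ia_{ij}\beta_i$ with $a_{ij}\in\mathbb Q_{p^r}$. Then $y_n=\sum_i\beta_i\theta_n(w_i)$, where $w_i=\sum_j\varphi^n(a_{ij})z_j$ depends only on $n$ modulo $r$. By (3), the valuations of the nonzero terms tend to the distinct numbers $v(\beta_i)+\operatorname{ord}w_i$. So, unless all $w_i$ vanish, one term dominates and $\mu=\min_i(v(\beta_i)+\operatorname{ord}w_i)$. ∎

Call a sequence $y$ *approximable* if, for every $M$, there is $y'\in\mathcal S(\mathbf C)$ with $v(y_n-y_n')\ge M$ for large $n$. Since $\theta_n(z)$ is bounded, we may then take $y'\in\mathcal S(A)$ with $A$ a finite extension of $\mathbb Q_p$.

Given functions $\phi_n:\mathbb Z/p^n\to L$, define their *additive periods* to be the sequences
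$$n\longmapsto\sum_{y\bmod p^n}\phi_{n+s}(b+p^sy)\,\zeta_n^{uy}\qquad(s\text{ large},\ 0\le b<p^s,\ u\in\mathbb Z_p^\times).$$

**Proposition 4.** Let $h$ be a locally analytic isometry of $\mathbb Z_p$. Then $F(n,u)=\sum_x\phi_n(x)\zeta_n^{uh(x)}$ obeys Iwasawa's law under either of these hypotheses:

(a) The additive periods lie in $\mathcal S(A)$ for an $r$-adapted $A$. In this case $r$ is a period in $n$.

(b) The additive periods are approximable, and all $\phi_n$ take values in one finite set.

*Proof.* By Galois conjugation over $L$, the valuation of $F(n,u)$ depends on $u$ only modulo a fixed open subgroup. So fix $u$. Let $y_n$ be the sum (2) for $\phi=\phi_n$, so that $v(F(n,u))=v(y_n)$. In case (a), $y\in\mathcal S(A)$ and Lemma 3 applies.

In case (b), $y$ is approximable. Write $F(n,u)=\sum_{0\le a<p^{n-j_0}}c_a\zeta_n^a$ with $c_a\in L_{j_0}$. Each $c_a$ is a sum of $p^{j_0}$ values of $\phi_n$ multiplied by powers of $\zeta_{j_0}$. So the $c_a$ lie in a finite set independent of $n$. By (1), there is $B$ such that for each large $n$, either $y_n=0$ or $v(y_n)\le B$.

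Approximate $y$ by $y'$ with $M=B+2$, and apply Lemma 3 to $y'$. On a class where $\mu<B+1$, we get $v(y_n)=v(y'_n)$ for large $n$. On every other class we get $v(y_n)>B$ for large $n$, hence $y_n=0$. ∎

## 4. Periods of test vectors

Let $G=PGL_2(\mathbb Q_p)$, $\mathbf n_x=\begin{pmatrix}1&x\\0&1\end{pmatrix}$ and $\mathbf a=\begin{pmatrix}p&0\\0&1\end{pmatrix}$. Let $\Pi$ be a smooth $\mathbb Z_p[G]$-module such that every $\Pi/p^k$ is admissible. Let $\xi\in\Pi$ be fixed by $\Gamma_0(p^e)\subset GL_2(\mathbb Z_p)$ for some $e$, and put $\xi_n=\mathbf a^n\xi$. A *functional* means a $\mathbb Z_p$-linear map $\Pi\to\mathcal O_L$.

We use two facts about smooth representations of $G$ over $\mathbb Z/p^k$.

- A finitely generated admissible representation has finite length [E1, Theorem 2.3.8].
- In a representation of finite length, the submodule generated by a finite set under $\mathbf a$ and $\mathbf n_{\mathbb Z_p}$ has Pontryagin dual finitely generated over $(\mathbb Z/p^k)[[\mathbf n_{\mathbb Z_p}]]$. This is the finiteness theorem behind Colmez's functor; see [Cz, §IV.2] and [E2, §4].

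**Proposition 5.** For every functional $\ell$, the sequence
$$W_n(\ell)=\sum_{x\bmod p^n}\ell(\mathbf n_x\xi_n)\,\zeta_n^x$$
is approximable.

*Proof.* Using a $\mathbb Z_p$-basis of $\mathcal O_L$, we may assume that $\ell$ takes values in $\mathbb Z_p$. Fix $k$. Put $R=(\mathbb Z/p^k)[[X]]$, $\varphi(X)=(1+X)^p-1$ and $\omega_n=\varphi^n(X)$.

*A recursion.* Let $M\subset\Pi/p^k$ be spanned by the $\mathbf n_x\xi_n$ with $x\in\mathbb Z_p$ and $n\ge0$. Let $1+X$ act on $M^\vee=\operatorname{Hom}(M,\mathbb Z/p^k)$ by composition with $\mathbf n_{-1}$. By the two facts, $M^\vee$ has finitely many $R$-generators $\ell_1=\ell,\ell_2,\dots,\ell_I$.

The map
$$\Theta_n:M^\vee\to R/\omega_n,\qquad\Theta_n(\ell')=\sum_{x\bmod p^n}\ell'(\mathbf n_x\xi_n)(1+X)^x,$$
is $R$-linear. Since $\mathbf n_{b+py}\xi_{n+1}=\mathbf n_b\mathbf a\,\mathbf n_y\xi_n$, we have
$$\Theta_{n+1}(\ell')=\sum_{b=0}^{p-1}(1+X)^b\,\varphi\big(\Theta_n(\ell'\circ\mathbf n_b\mathbf a)\big).$$
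Express each $\ell_i\circ\mathbf n_b\mathbf a$ in terms of the generators. We obtain a matrix $Q$ over $R$ and a vector $w\in R^I$ such that
$$(\Theta_n(\ell_i))_i\equiv\Phi^n(w)\pmod{\omega_n},\qquad\text{where }\Phi(x)=Q\,\varphi(x).$$

*Solving the recursion.* Map $R$ to $W_k(\mathcal O^\flat)$ by $1+X\mapsto[\varepsilon]$, and let $\Phi$ act on $\mathcal N=W_k(\mathbf C^\flat)^I$. This module has finite length, and $\varphi$ is bijective on the coefficient ring. By Fitting's lemma, $\mathcal N=\ker\Phi^{n_0}\oplus\Phi^{n_0}\mathcal N$ for some $n_0$.

The map $\Phi$ is bijective on the second summand. As $\mathbf C^\flat$ is algebraically closed, that summand is $W_k(\mathbf C^\flat)\otimes_{\mathbb Z/p^k}\mathcal N^{\Phi=1}$ [Fo, §A1.2]. Write it as $\bigoplus_jW_{k_j}(\mathbf C^\flat)z_j$ with $\Phi z_j=z_j$. If $\Phi^{n_0}w=\sum_jy_jz_j$, then
$$\Phi^nw=\sum_j\varphi^{n-n_0}(y_j)\,z_j\qquad(n\ge n_0).\tag{4}$$

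All the $\Phi^nw$ lie in $W_k(\mathcal O^\flat)^I$. Each coordinate map $\mathcal N\to W_{k_j}(\mathbf C^\flat)$ is linear, hence bounded on this lattice. So $\varphi^n(y_j)$ is bounded as $n\to\infty$, which forces $y_j\in W_{k_j}(\mathcal O^\flat)$.

*Evaluating.* Choose $0\ne t\in\mathcal O^\flat$ with all $[t]z_j$ integral. Lift $y_j$ to $\tilde y_j\in W(\mathcal O^\flat)$, and lift the first coordinate of $[t]z_j$ to $\tilde z_j\in W(\mathcal O^\flat)$. Multiply (4) by $[t]$ and apply $\theta_n$, which kills $\omega_n$:
$$\theta_n([t])\,W_n(\ell)\equiv\sum_j\theta_{n_0}(\tilde y_j)\,\theta_n(\tilde z_j)\pmod{p^k}.$$
Now $v(\theta_n[t])\to0$ and $[t]^{-1}\tilde z_j\in\widetilde{\mathbf B}^\dagger$. So for large $n$, $W_n(\ell)$ agrees modulo $p^{k-1}$ with a member of $\mathcal S(\mathbf C)$. ∎

Write a quadratic étale algebra over $\mathbb Q_p$ as $\mathbb Q_p[\sqrt D]$ with $v(D)\ge2$, and embed it by $\sqrt D\mapsto\begin{pmatrix}0&1\\D&0\end{pmatrix}$. Let $\mathsf T\subset G$ be the resulting torus. Put
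$$t_x=1+x\sqrt D,\qquad U_N=\{t_x:x\in p^N\mathbb Z_p\},\qquad U=U_0 .$$
The series $\sum_iD^ix^{2i+1}/(2i+1)$ is an analytic isometry of $\mathbb Z_p$, and it defines a group isomorphism $U\cong\mathbb Z_p$. Multiplying $D$ by powers of $p^2$ makes $U$ as small as we like.

For $N\ge e$, the vector $\xi_N$ is fixed by the lower triangular subgroup of $GL_2(\mathbb Z_p)$. Since $t_x=\mathbf n_x\begin{pmatrix}1-Dx^2&0\\Dx&1\end{pmatrix}$, we get
$$t_x\xi_N=\mathbf n_x\xi_N\qquad(x\in\mathbb Z_p).\tag{5}$$

**Theorem 6.** Let $\Gamma\cong\mathbb Z_p$ contain $U$ with index $p^j$. Let $(\ell_\sigma)_{\sigma\in\Gamma}$ be functionals with $\ell_{\sigma t}=\ell_\sigma\circ t$ for $t\in U$. Suppose that the values $\ell_\sigma(g\xi)$, for $g\in G$, form a finite set. Then
$$P(\chi_{n,u})=\sum_{\sigma\in\Gamma/\Gamma^{p^n}}\chi_{n,u}(\sigma)\,\ell_\sigma(\xi_{n-j})$$
obeys Iwasawa's law.

*Proof.* Write $t_x=\gamma^{p^jh_0(x)}$, so that $h_0$ is an analytic isometry. For $0\le i<p^j$, put
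$$h(i+p^jx)=i+p^jh_0(x),\qquad\phi_n(i+p^jx)=\ell_{\gamma^i}(\mathbf n_x\xi_{n-j}).$$
By (5), $P(\chi_{n,u})=\sum_x\phi_n(x)\zeta_n^{uh(x)}$. The additive period attached to $s\ge j$, $b=i+p^jb'$ and $u$ is
$$W_n\big(\ell_{\gamma^i}\circ\mathbf n_{b'}\mathbf a^{s-j}\operatorname{diag}(u^{-1},1)\big).$$
Apply Propositions 5 and 4(b). ∎

We also need a quantitative form of the test vector theorem of [FMP, V2]. We include the short proof.

**Lemma 7.** Let $\xi$ be the newvector of a generic irreducible unitary representation of $G$. Let $\chi$ be a unitary character of $\mathsf T$ that is trivial on $U_N$ but not on $U_{N-1}$. For large $N$,
$$\int_{\mathsf T}\langle t\xi_N,\xi_N\rangle\chi(t)\,dt=\operatorname{vol}(U)\,p^{-N}\,\langle\xi-\mathbf n_{1/p}\xi,\xi\rangle\ne0 .$$

*Proof.* The matrix coefficient is bi-invariant under the lower triangular subgroup of $GL_2(\mathbb Z_p)$. An element of $\mathsf T\setminus U$ has the form
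$$\begin{pmatrix}w&1\\D&w\end{pmatrix}=\begin{pmatrix}1&0\\w&1\end{pmatrix}\begin{pmatrix}0&1\\D-w^2&0\end{pmatrix}\begin{pmatrix}1&0\\w&1\end{pmatrix},\qquad w\in p\mathbb Z_p .$$
So the coefficient there depends only on $v(D-w^2)$. Multiplication by $t_x\in U$ multiplies $D-w^2$ by the unit $(1-Dx^2)/(1+wx)^2$. Hence each nontrivial coset of $U$ contributes zero.

On $U$, (5) shows that the coefficient is $\langle\mathbf n_{x/p^N}\xi,\xi\rangle$, which depends only on $v(x)$. Orthogonality of characters gives the formula. The value is nonzero because $\mathbf n_{1/p}$ does not fix $\xi$, whose Kirillov function is nonzero at $1$. ∎

### Proof of Theorem A

We have $\mathcal G=\widehat K^\times/K^\times\widehat{\mathbb Q}^\times\prod_{q\ne p}\mathcal O_{c,q}^\times$. Write $K_p=\mathbb Q_p[\sqrt D]$ with $v(D)$ so large that $U$ embeds in $\Gamma$, with index $p^j$, say.

If $q\ne p$ is not split in $K$, the image of $K_q^\times$ in $\mathcal G$ is finite. So $\chi_q$ is constant on the branch. By the theorem of Tunnell and Saito, Lemma 7 and the sign hypothesis, a single definite quaternion algebra $B\supset K$, split at $p$, carries the toric functionals for all large $n$.

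Let $\pi^B$ be the transfer of $f$ to $B$. For pure tensors $f_1,f_2\in\pi^B$, Waldspurger's formula [YZZ, Theorem 1.4] reads
$$\int f_1(t)\chi(t)\,dt\int f_2(t)\chi^{-1}(t)\,dt=c_0\,L(f/K,\chi,1)\prod_q I_q .$$
Here the integrals are over $\widehat K^\times/K^\times\widehat{\mathbb Q}^\times$, and $c_0\ne0$ is independent of $\chi$. The factor $I_q$ is a constant times $L(\frac12,\pi_q,\chi_q)^{-1}\int\langle tf_{1,q},f_{2,q}\rangle\chi_q(t)\,dt$.

Choose the local vectors as follows.

- At almost all $q$, take spherical vectors, so that $I_q=1$.
- At the remaining non-split $q\ne p$, take eigenvectors for $K_q^\times$ with $I_q\ne0$.
- At the remaining split $q\ne p$, take the newvectors of the twists by $\chi_0^{\pm1}$, twisted back. Here $I_q$ is a constant times a product of two normalized Hecke integrals. Since $\chi_q/\chi_{0,q}$ is unramified, both are constant and nonzero.
- At $p$, take the newvector translated by $\mathbf a^{n-j}$. For large $n$ the local $L$-factor is $1$, so $I_p$ is a nonzero constant times $p^{-n}$ by Lemma 7.

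Thus $f_i=\mathbf a^{n-j}\xi^{(i)}$ for two fixed forms $\xi^{(i)}$. Their lines are defined over $\overline{\mathbb Q}$, so we may scale them to have algebraic values in some $\mathcal O_L$ containing the values of $\chi_0$. They are fixed by a compact open subgroup $H$ of $\prod'_{q\neq p}B_q^\times$ containing $\prod_{q\ne p}\mathcal O_{c,q}^\times$.

Let $\Pi$ be the module of locally constant $\mathcal O_L$-valued functions on the compact space $B^\times\backslash\widehat B^\times/\widehat{\mathbb Q}^\times H$. Each $\Pi/p^k$ is admissible, and each element of $\Pi$ takes finitely many values. So Theorem 6 applies to $\xi^{(1)}$ and $\xi^{(2)}$, with
$$\ell_\sigma(\phi)=\sum_{\eta\in\Delta}\chi_0^{\pm1}(\eta)\,\phi(\eta\sigma).$$
Call the resulting functions $P_1$ and $P_2$. The two global integrals are constants times $p^{-n}P_1(\chi_{n,u})$ and $p^{-n}P_2(\chi_{n,-u})$. Hence
$$p^nL(f/K,\chi_{n,u},1)=\Omega\,P_1(\chi_{n,u})\,P_2(\chi_{n,-u})$$
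for a constant $\Omega\ne0$. The theorem follows. ∎

## 5. The cyclotomic tower

Let $V$ be a two-dimensional de Rham $L$-representation of $G_{\mathbb Q_p}$ with Hodge–Tate weights $0$ and $k-1\ge1$. Our convention gives the cyclotomic character weight $1$. Write $\operatorname{Fil}^0D_{\rm dR}(V)=L\omega$.

The Hodge–Tate projection to weight zero, in the basis $\omega$, is an equivariant surjection
$$\tilde\alpha:\mathbf C\otimes_{\mathbb Q_p}V\to\mathbf C\otimes_{\mathbb Q_p}L.$$
Let $\iota:\mathbf C\otimes L\to\mathbf C$ be multiplication, and put $\alpha=\iota\tilde\alpha$. The restriction of $\alpha$ to $V$ is nonzero, $L$-linear and $G_L$-equivariant.

**Lemma 8.** The space $\alpha(V)$ is $r$-adapted for some $r$. If $V=V_pE$ for an elliptic curve $E/\mathbb Q_p$, it is $2$-adapted.

*Proof.* Write $\alpha(V)=L\alpha_1+L\alpha_2$ with $\alpha_1\ne0$, and put $\rho=\alpha_2/\alpha_1$. Let $\varpi$ be a uniformizer of $L$, let $e_L$ be its ramification index, and let $\breve L$ be the completion of $L^{\rm ur}$.

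Suppose $\rho\notin\breve L$. If $c\in L^{\rm ur}$ and $v(\rho-c)\in v(L^\times)$, we can increase $v(\rho-c)$ by changing $c$, since $L^{\rm ur}$ and $\mathbf C$ have the same residue field. This process must stop, so $v(\rho-c)\notin v(L^\times)$ for some $c$. Take the elements $\varpi^i\alpha_1$ and $\varpi^i(\alpha_2-c\alpha_1)$ with $0\le i<e_L$.

Suppose $\rho\in\breve L$. The kernel of $\alpha$ on $\breve L\otimes_LV$ is then a line stable under the inertia group of $L$. That group does not act by scalars, because the weights are distinct. So $\rho$ is at most quadratic over $L$, and $L(\rho)/L$ is unramified. Take the elements $\varpi^i\alpha_1$.

Now let $T=T_pE$. Some inertia element $g$ acts on $T$ with finite order prime to $p$ and with determinant a generator of $\mu_{p-1}$. This determinant is not a square, so $g$ is not scalar. Hence $g$ has two eigenvalues in $\mathbb Q_{p^2}$ that are distinct modulo $p$.

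Let $\beta_1,\beta_2$ be the images of its eigenvectors under $\alpha$. If both are nonzero, then $g$ multiplies $\beta_1/\beta_2$ by a unit that is not $1$ in the residue field. Since $g$ acts trivially on the residue field, $v(\beta_1/\beta_2)\notin\mathbb Z$. ∎

Put $F_N=\mathbb Q_p(\zeta_N)$, and let $\sigma_a$ send $\zeta_N$ to $\zeta_N^a$. For $z=(z_N)\in H^1_{\rm Iw}(\mathbb Q_p,V)$ and $\chi$ of conductor $p^N$, define
$$P_z(\chi)=\tau(\chi)\sum_{a\in(\mathbb Z/p^N)^\times}\chi^{-1}(a)\,\iota(\sigma_a\exp^*_\omega z_N).$$
Here $\exp^*_\omega z_N\in F_N\otimes L$ is the coordinate of the dual exponential.

**Theorem 9.** On every branch, $P_z$ obeys Iwasawa's law, with the period $r$ of Lemma 8.

*Proof.* Let $\mathbf D^\dagger\subset\widetilde{\mathbf B}^\dagger\otimes_{\mathbb Q_p}V$ be the overconvergent $(\varphi,\Gamma)$-module of $V$. For $Z\in\mathbf D^\dagger$ and large $N$, the element $Y_N(Z)=\tilde\alpha(\theta_NZ)$ lies in $F_N\otimes L$ [Be, §5.3]. The map $Y_N$ commutes with the $\sigma_a$, and by its definition
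$$(\iota Y_N(Z))_N\in\mathcal S(\alpha(V)).$$

By the theorems of Fontaine and Cherbonnier–Colmez, $z$ corresponds to an element $Z\in(\mathbf D^\dagger)^{\psi=1}$, and
$$p^N\exp^*_\omega z_N=Y_N(Z)\qquad(N\gg0);$$
see [CC, Théorème IV.2.1]. Write $Y_N(Z)=\sum_{x\bmod p^N}\zeta_N^x\otimes c_N(x)$ with $c_N(x)\in L$. Since $\tau(\chi)\tau(\chi^{-1})=\chi(-1)p^N$,
$$P_z(\chi)=\chi(-1)\sum_{p\nmid x}c_N(x)\chi(x).$$

Take $\gamma=1+p$, so that $\chi_{n,u}$ has conductor $p^{n+1}$. The last sum is $\sum_x\phi_n(x)\zeta_n^{uh(x)}$, where
$$h(x)=\frac{\log(1+px)}{\log(1+p)},\qquad\phi_n(x)=\sum_{\eta\in\mu_{p-1}}\chi_0(\eta)\,c_{n+1}(\eta(1+px)).$$

It remains to compute the additive periods. Put $t=s+1$ and $Z_c=\psi^t([\varepsilon]^{-c}Z)\in\mathbf D^\dagger$. For any system of representatives $c$ of $\mathbb Z_p/p^t$, we have $Z=\sum_c[\varepsilon]^c\varphi^t(Z_c)$. Hence $Y_{n+t}(Z)=\sum_c\zeta_{n+t}^cY_n(Z_c)$. The $\zeta_{n+t}^c$ form a basis of $F_{n+t}/F_n$, so
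$$\sum_{y\bmod p^n}\zeta_n^y\otimes c_{n+t}(c+p^ty)=Y_n(Z_c).$$
The additive period attached to $(s,b,u)$ is therefore
$$\iota Y_n\Big(\sum_\eta\chi_0(\eta)\,\sigma_{u/\eta}Z_{\eta(1+pb)}\Big).$$
This lies in $\mathcal S(\alpha(V))$. Apply Proposition 4(a). ∎

### Proof of Theorem B

Kato [Ka, Theorem 12.5] constructs a class $z$, for a suitable twist $V$ of the Galois representation of $f$, with the following property. On each branch and for large conductor, $P_z(\chi)$ is a nonzero constant times $\tau(\chi)L(f,\chi^{-1},1)/\Omega_f^\pm$. These values are nonzero for large conductor, by Rohrlich for $k=2$ and by Jacquet–Shalika and the functional equation for $k>2$ [Ka, Theorem 13.5].

Now apply Theorem 9. For an elliptic curve we have $r=2$. Moreover $L=\mathbb Q_p$, so the valuation does not depend on $u$. ∎

This proves the regular growth observed in [DL, LPP].

**Corollary 10.** Let $E/\mathbb Q$ have additive reduction at $p$, and let $\vartheta_n\in\mathbb Q_p[\Gamma/\Gamma^{p^n}]$ be its Mazur–Tate elements on a branch. For large $n$ of fixed parity, $\mu(\vartheta_n)$ is constant and $\lambda(\vartheta_n)=Ap^n+B$ with $A,B\in\mathbb Q$.

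*Proof.* Since $a_p(E)=0$, the element $\vartheta_n$ is $\gamma^{p^{n-1}}-1$ times a polynomial in $\gamma$ of degree less than $d_n$. Therefore $p^{n-1}\le\lambda(\vartheta_n)<p^n$, and
$$v(\chi_{n,1}(\vartheta_n))=\mu(\vartheta_n)+\lambda(\vartheta_n)/d_n.$$
So $\mu(\vartheta_n)$ is the integer part of $v(\chi_{n,1}(\vartheta_n))-\frac1{p-1}$. Both claims now follow from Theorem B. ∎

## 6. The leading constant for elliptic curves

From now on $p\ge5$, $T=T_pE$, and $\omega$ is a Néron differential. For a minimal equation of $E$, put
$$\delta=\min\big(v(c_4)/4,\ v(c_6)/6\big)\in[0,1).$$

**Proposition 11.** Suppose that $E$ is potentially supersingular. Let $z\in H^1_{\rm Iw}(\mathbb Q_p,T)$, and suppose that $v(P_z(\chi_{n,1}))=\mu^\pm+\lambda^\pm p^{-n}$ for large $n$ on some branch. Then $\mathfrak h\in\{\frac13,\frac12,\frac23,1\}$, and statements (1) and (2) of Theorem C hold with $\mu^\pm-\delta$ in place of $a^\pm$.

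*Proof.* The operations on $Z$ in the proof of Theorem 9 preserve integrality. So for any basis $t_1,t_2$ of $T$ there are $w_1,w_2\in\widetilde{\mathbf B}^\dagger$ with $\operatorname{ord}w_i\ge0$ and
$$v(P_z(\chi_{n,1}))=v\big(\alpha(t_1)\theta_n(w_1)+\alpha(t_2)\theta_n(w_2)\big)\qquad(n\gg0).\tag{6}$$

The smooth model $\mathcal E/\mathcal O_{\mathbf C}$ has a generating differential $\omega_{\mathcal E}$ with $v(\omega_{\mathcal E}/\omega)=\delta$. The Hasse invariant has weight $p-1$, so either $\mathfrak h=1$ or $\mathfrak h\equiv-(p-1)\delta\pmod{\mathbb Z}$. Since $2\delta\in\frac12\mathbb Z\cup\frac13\mathbb Z$, this gives the list of values of $\mathfrak h$.

Up to sign, $\alpha(t)\omega$ is the image of $t$ under the Hodge–Tate map $d\log$ (see [Cm]). Thus $\nu(t):=v(\alpha(t))-\delta$ is the valuation of $d\log(t)/\omega_{\mathcal E}$.

*Case $\mathfrak h<1$.* Here $\frac1{p+1}<\mathfrak h<\frac p{p+1}$. By [Kz, Chapter 3], $\mathcal E$ has a canonical subgroup $\mathcal C$, whose conormal module is $\mathcal O_{\mathbf C}/p^{1-\mathfrak h}$. Moreover $\mathcal E/\mathcal C$ has Hasse valuation $1-\mathfrak h$.

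In Oort–Tate coordinates [OT], the Cartier dual $\mathcal C^D$ is given by $y^p=by$ with $v(b)=\mathfrak h$, and $d\log$ is a unit times $y$. The map $T\to\mathcal C^D(\mathbf C)$ is onto, and $\mathfrak h/(p-1)<1-\mathfrak h$. Hence the minimum of $\nu$ on $T$ is $\kappa=\mathfrak h/(p-1)$.

Apply the same argument to $\mathcal E/\mathcal C$, and pull back differentials along $\mathcal E\to\mathcal E/\mathcal C$. This shows that, on the image in $T$ of the dual isogeny, the minimum of $\nu$ is
$$\kappa'=(1-\mathfrak h)+\frac{1-\mathfrak h}{p-1}=\frac{p(1-\mathfrak h)}{p-1}.$$
We have $0<\kappa'-\kappa<1$. So elements $t_1,t_2$ with $\nu(t_1)=\kappa$ and $\nu(t_2)=\kappa'$ form a basis of $T$. By (6) and (3),
$$\mu^\pm-\delta=\min(\kappa+\operatorname{ord}w_1,\ \kappa'+\operatorname{ord}w_2).$$

*Case $\mathfrak h=1$.* Over $\mathcal O_{\mathbf C}/p$, the kernel of Frobenius is the self-dual group scheme $\boldsymbol\alpha_p$. So $d\log$ on $\mathcal E[p]$ is Frobenius followed by a closed immersion $\boldsymbol\alpha_p\to\mathbb G_a$. In a formal parameter $x$, it is therefore a unit times $x^p$.

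Every nonzero $p$-torsion point has $v(x)=1/(p^2-1)$. Hence $\nu=\kappa:=p/(p^2-1)$ on all of $T\setminus pT$. It follows that $\alpha(t_2)/\alpha(t_1)=[c]+\rho'$, with $c\in\overline{\mathbb F}_p\setminus\mathbb F_p$ and $v(\rho')>0$. The sum in (6) becomes
$$\alpha(t_1)\Big(\theta_n\big(w_1+[c^{p^n}]w_2\big)+\rho'\theta_n(w_2)\Big).$$
Put $m_0=\min_i\operatorname{ord}w_i$. Then $\mu^\pm\ge\delta+\kappa+m_0$. Since $c^p\ne c$, at least one of any two consecutive $n$ has $\operatorname{ord}(w_1+[c^{p^n}]w_2)=m_0$. These elements depend periodically on $n$, so (3) gives equality for at least one sign. ∎

## 7. Proof of Theorem C

Let $\Lambda=\mathbb Z_p[[\Gamma]]$, $\omega_n=\gamma^{p^n}-1$ and $\Lambda_n=\Lambda/\omega_n$. Let $k_n$ be the completion of $\mathbb Q_n$ at $p$, with ring of integers $\mathcal O_n$. Write $x_n\sim y_n$ if $x_n-y_n$ is eventually constant.

Suppose that the transition maps of a projective system $(A_n)$ have finite kernel and cokernel for large $n$. Put
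$$\nabla A_n=\operatorname{length}\ker(A_n\to A_{n-1})-\operatorname{length}\operatorname{coker}(A_n\to A_{n-1}).$$
This is additive in exact sequences. For a morphism $f$ of systems, put $\nabla f=\nabla\operatorname{coker}f-\nabla\ker f$ when both terms are defined. Then $\nabla(gf)=\nabla g+\nabla f$.

For a finitely generated torsion $\Lambda$-module $N$,
$$\nabla(N/\omega_n)\sim\mu(N)\,d_n,\qquad\nabla(N[\omega_n])\sim0.\tag{7}$$
The first formula is Iwasawa's. In the second, the transition map is $\omega_n/\omega_{n-1}$. The modules $N[\omega_n]$ stabilize, and this map becomes multiplication by $p$.

### Step 1. Global duality

Let $\Sigma$ be the set of primes dividing $p$ or the conductor of $E$. Put $H^i_n=H^i(\mathcal O_{\mathbb Q_n}[1/\Sigma],T)$ and $\mathbf H^i=\varprojlim H^i_n$. Then $H_n^2=\mathbf H^2/\omega_n$, and there are exact sequences
$$0\to\mathbf H^1/\omega_n\to H^1_n\to\mathbf H^2[\omega_n]\to0 .$$
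By [Ka, Theorem 12.4], $\mathbf H^2$ is torsion and $\mathbf H^1$ is torsion-free of rank one.

Choose $z\in\mathbf H^1$ generating the localization of $\mathbf H^1$ at $p\Lambda$. Then $\mathbf H^1/\Lambda z$ has $\mu$-invariant zero. If $f:\Lambda_n\to H^1_n$ sends $1$ to the image $z_n$ of $z$, then (7) gives
$$\nabla f\sim0.\tag{8}$$
Over the fraction field of $\Lambda$, the class $z$ is a nonzero multiple of Kato's class. So $P_z(\chi_{n,1})\ne0$ on the trivial branch for large $n$. By Theorem 9,
$$v(P_z(\chi_{n,1}))=\mu^\pm+\lambda^\pm p^{-n}.\tag{9}$$

Let $X_n$ be the dual of the $p^\infty$-Selmer group over $\mathbb Q_n$, and let $S_n$ be the compact Selmer group. Put $M_n=H^1(k_n,T)/H^1_f(k_n,T)$. The Poitou–Tate sequence, which is compatible with corestriction, is
$$0\to S_n\to H^1_n\xrightarrow{g}M_n\to X_n\to H^2_n\to\bigoplus_{w\mid\Sigma}H^2(\mathbb Q_{n,w},T)\to E(\mathbb Q_n)[p^\infty]^\vee\to0.$$

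The ranks of the $S_n$ are bounded, by Kato and Rohrlich [Ka, §14]. Their torsion subgroups $E(\mathbb Q_n)[p^\infty]$ are bounded, by Ribet's theorem on cyclotomic torsion. By inflation–restriction, $S_{n_0}=S_n[\omega_{n_0}]$ for $n\ge n_0$. For large $n_0$, multiplication by $\omega_{n_0}$ therefore embeds $S_n/S_{n_0}$ in the torsion of $S_n$. So the $S_n$ stabilize under restriction.

This has two consequences. Corestriction on $S_n$ is eventually multiplication by $p$, so $\nabla S_n\sim0$. Also $X_n/\text{torsion}=\operatorname{Hom}(S_n,\mathbb Z_p)$ stabilizes, so $\nabla X_n=e_n-e_{n-1}$.

The local $H^2$ terms are the coinvariants of a $\Lambda$-module that is finitely generated over $\mathbb Z_p$. So (7) and (8) give
$$\nabla(gf)\sim e_n-e_{n-1}-\mu(\mathbf H^2)\,d_n.\tag{10}$$

### Step 2. A local computation of $\nabla(gf)$

For lattices $A,B$ in one $\mathbb Q_p$-vector space, let $[A:B]$ be the length of $A/B$, extended additively to non-nested lattices. A superscript $0$ denotes the kernel of $\operatorname{Tr}=\operatorname{Tr}_{k_n/k_{n-1}}$.

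By local duality, $\exp^*_\omega$ identifies $M_n$ with the trace dual of the lattice $\log_\omega E(k_n)\subset k_n$. Corestriction becomes $\operatorname{Tr}$. Put $y_n=\exp_\omega^*z_n$.

Consider the square formed by $gf$ at levels $n$ and $n-1$. Computing its Euler characteristic by rows and by columns gives, for large $n$,
$$\nabla(gf)=[M_n^0:\omega_{n-1}\Lambda y_n]-[M_{n-1}:\operatorname{Tr}M_n].$$

Let $\mathfrak D_n$ be the inverse different of $k_n/\mathbb Q_p$, and put
$$l_n=[M_n:\mathfrak D_n]=[\mathcal O_n:\log_\omega E(k_n)].$$
Since $\operatorname{Tr}\mathfrak D_n=\mathfrak D_{n-1}$, we have $l_n=[M_n^0:\mathfrak D_n^0]+[\operatorname{Tr}M_n:\mathfrak D_{n-1}]$. Hence
$$\nabla(gf)=[\mathfrak D_n^0:\omega_{n-1}\Lambda y_n]+l_n-l_{n-1}.$$

We now identify $\mathfrak D_n^0$. An element $y\in F_{n+1}$ with trace zero to $F_n$ is uniquely $\sum_{p\nmid a}c_a\zeta_{n+1}^a$, where the $c_a\in\mathbb Q_p$ sum to zero on each class modulo $p^n$. Then $\operatorname{Tr}_{F_{n+1}/\mathbb Q_p}(y\zeta_{n+1}^{-a})$ equals $p^{n+1}c_a$ if $p\nmid a$, and $0$ otherwise. Taking $\mu_{p-1}$-invariants gives
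$$\mathfrak D_n^0=p^{-n-1}\omega_{n-1}\Lambda\tilde\zeta,\qquad\tilde\zeta=\sum_{\eta\in\mu_{p-1}}\zeta_{n+1}^\eta .$$

Through $\chi=\chi_{n,1}$, the space $k_n^0$ is a line over $\mathbb Q_p(\zeta_n)$. The $\chi^{-1}$-resolvent of $\tilde\zeta$ is $\tau(\chi^{-1})=p^{n+1}/\tau(\chi)$. So the ratio of $\omega_{n-1}y_n$ to the displayed generator of $\mathfrak D_n^0$ is $P_z(\chi)$. Therefore
$$\nabla(gf)=d_n\,v(P_z(\chi_{n,1}))+l_n-l_{n-1}.\tag{11}$$

### Step 3. The volume term

Let $\omega'$ be a minimal differential over $k_n$, and let $E_1(k_n)$ be the kernel of reduction. Since $p\ge5$, the ratio $\omega'/\omega$ has normalized $k_n$-valuation $\lfloor p^n\delta\rfloor$. The map $\log_{\omega'}$ is an isometry near the origin, and its kernel is the torsion subgroup. Hence
$$l_n=1-\lfloor p^n\delta\rfloor-v\big(\#(E(k_n)/E_1(k_n))\big)+v\big(\#E(k_n)[p^\infty]\big).$$

We treat the last three terms in turn.

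- Since $12\delta\in\mathbb Z$ and $p^2\equiv1\pmod{12}$, the fractional part of $p^n\delta$ depends only on the parity of $n$.
- If $\delta>0$, then $p^n\delta\notin\mathbb Z$. The reduction stays additive, and $v(\#(E/E_1))=1$. If $\delta=0$, this valuation is constant, or $n$ plus a constant in the split multiplicative case.
- The group $E(k_n)[p^\infty]$ is dual to $H^2(k_n,T)$. By (7), its length has eventually constant differences.

So for large $n$, the quantity $l_n-l_{n-1}+\delta d_n$ depends only on the parity of $n$.

Combining this with (9), (10) and (11), we obtain
$$e_n-e_{n-1}=a^\pm d_n+b^\pm,\qquad a^\pm=\mu^\pm-\delta+\mu(\mathbf H^2).$$
Since $\mu(\mathbf H^2)\in\mathbb Z_{\ge0}$, statements (1) and (2) follow from Proposition 11. ∎

## References

- [Be] L. Berger, *Représentations p-adiques et équations différentielles*, Invent. Math. 148 (2002).
- [BKO] A. Burungale, S. Kobayashi, K. Ota, *The p-adic valuation of local resolvents, generalized Gauss sums and anticyclotomic Hecke L-values of imaginary quadratic fields at inert primes*, Amer. J. Math.
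- [BKNO] A. Burungale, S. Kobayashi, K. Nakamura, K. Ota, *Anticyclotomic Iwasawa theory of CM elliptic curves at ramified primes*, arXiv:2608.06879.
- [CC] F. Cherbonnier, P. Colmez, *Théorie d'Iwasawa des représentations p-adiques d'un corps local*, J. Amer. Math. Soc. 12 (1999).
- [Cm] R. Coleman, *Hodge–Tate periods and p-adic abelian integrals*, Invent. Math. 78 (1984).
- [Cz] P. Colmez, *Représentations de $GL_2(\mathbb Q_p)$ et $(\varphi,\Gamma)$-modules*, Astérisque 330 (2010).
- [De] D. Delbourgo, *On the p-adic Birch, Swinnerton-Dyer conjecture for non-semistable reduction*, J. Number Theory 95 (2002).
- [DL] A. Doyon, A. Lei, *Congruences between Ramanujan's tau function and elliptic curves, and Mazur–Tate elements at additive primes*, arXiv:2103.06154.
- [E1] M. Emerton, *Ordinary parts of admissible representations of p-adic reductive groups I*, Astérisque 331 (2010).
- [E2] M. Emerton, *On a class of coherent rings, with applications to the smooth representation theory of $GL_2(\mathbb Q_p)$ in characteristic p*, preprint (2008).
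- [FL] B. Forrás, A. Lei, *Iwasawa theory of CM elliptic curves at potentially supersingular primes*, arXiv:2609.13063.
- [FMP] D. File, K. Martin, A. Pitale, *Test vectors and central L-values for GL(2)*, Algebra Number Theory 11 (2017).
- [Fo] J.-M. Fontaine, *Représentations p-adiques des corps locaux I*, The Grothendieck Festschrift II (1990).
- [Ka] K. Kato, *p-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).
- [Ko] S. Kobayashi, *Iwasawa theory for elliptic curves at supersingular primes*, Invent. Math. 152 (2003).
- [Ku] M. Kurihara, *On the Tate Shafarevich groups over cyclotomic fields of an elliptic curve with supersingular reduction I*, Invent. Math. 149 (2002).
- [Kz] N. Katz, *p-adic properties of modular schemes and modular forms*, Lecture Notes in Math. 350 (1973).
- [LN] A. Lei, P. Neamti, *Anticyclotomic Iwasawa theory at potentially ordinary primes*, arXiv:2611.03195.
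- [LPP] A. Lei, R. Pollack, N. Pratap, *On the Iwasawa invariants of Mazur–Tate elements of elliptic curves at additive primes*, arXiv:2412.16629.
- [Ma] B. Mazur, *Rational points of abelian varieties with values in towers of number fields*, Invent. Math. 18 (1972).
- [OT] F. Oort, J. Tate, *Group schemes of prime order*, Ann. Sci. ÉNS 3 (1970).
- [Po] R. Pollack, *On the p-adic L-function of a modular form at a supersingular prime*, Duke Math. J. 118 (2003).
- [PR] B. Perrin-Riou, *Arithmétique des courbes elliptiques à réduction supersingulière en p*, Experiment. Math. 12 (2003).
- [PW] R. Pollack, T. Weston, *On anticyclotomic μ-invariants of modular forms*, Compos. Math. 147 (2011).
- [Sp] F. Sprung, *The Šafarevič–Tate group in cyclotomic $\mathbb Z_p$-extensions at supersingular primes*, J. reine angew. Math. 681 (2013).
- [Ta] J. Tate, *p-divisible groups*, Proc. Conf. Local Fields (Driebergen), Springer (1967).
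- [V1] V. Vatsal, *Special values of anticyclotomic L-functions*, Duke Math. J. 116 (2003).
- [V2] V. Vatsal, *Test vectors for some ramified representations*, arXiv preprint (2018).
- [YZZ] X. Yuan, S.-W. Zhang, W. Zhang, *The Gross–Zagier formula on Shimura curves*, Ann. of Math. Studies 184 (2013).
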